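# Ramanujan 2-lift towers in every degree, and the asymptotic Bilu–Linial conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ there is an infinite tower of 2-lifts of non-bipartite $d$-regular Ramanujan graphs. Almost every $d$-regular Ramanujan graph is the base of such a tower, and the girth in our towers grows logarithmically. We also prove that every graph of maximum degree $d$ has a signing of norm at most $(2+o(1))\sqrt d$. Thus the Bilu–Linial conjecture, recently disproved in its exact form, holds asymptotically.

## 1. Introduction

Graphs are finite and simple. A $d$-regular graph is *Ramanujan* if all its eigenvalues, apart from one copy of $d$, lie in $[-2\sqrt{d-1},2\sqrt{d-1}]$. Such a graph is connected and non-bipartite. A signing $s:E(G)\to\{\pm1\}$ defines a 2-lift of $G$, whose spectrum is that of $G$ together with that of the signed adjacency matrix $A_s$.

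Bilu and Linial [BL] proposed building Ramanujan graphs of every degree by repeated 2-lifts. To this end they conjectured that every $d$-regular graph has a signing with $\|A_s\|\le2\sqrt{d-1}$.

**Known results on towers.** Marcus, Spielman and Srivastava [MSS] carried out this program for bipartite graphs. Non-bipartite Ramanujan 2-lift towers have been known only in special degrees, through number theory. Kharlampovich, Pak and Vdovina [KPV] construct strongly explicit towers of multigraphs for $d=p+1$ with $p\equiv1\pmod{17}$ prime, extending a cubic tower of Kharlampovich and Vdovina.

For general $d$, iterated 2-lifts give the bound $2\sqrt{d-1}+\varepsilon$ [MOP]. Huang, McKenzie and Yau [HMY] proved that Ramanujan graphs exist in every degree, and the preprint [OA] gives a deterministic polynomial-time construction. Neither result provides covering maps.

**Known results on signings.** The conjecture is false for $d=3$ (Xu [X]) and for every $d\geq 3$ (Beiruty [B1]). Xu asks whether it holds for Ramanujan base graphs. For arbitrary graphs the bound $c\sqrt{d-1}$ was proved with $c=2\sqrt2$ [RS], then $(3+\sqrt5)/2$ [LZ], then $1+\sqrt2$ [B1], and most recently $\sqrt5$ [B2].

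We prove the following.

**Theorem A.** *Fix $d\ge3$ and let $n\to\infty$ with $dn$ even. All but an $o(1)$ fraction of the $d$-regular Ramanujan graphs $G_0$ on $n$ labelled vertices are the base of an infinite tower of 2-lifts $G_0\leftarrow G_1\leftarrow\cdots$ such that*

1. *every $G_k$ is Ramanujan;*
2. *for all large $k$, the girth of $G_k$ is at least $10^{-3}\log_{d-1}(|V(G_k)|/2)$.*

*In particular, such towers exist in every degree. Given $G_0$, a randomized algorithm produces each $G_k$ in time polynomial in its size, and succeeds at all levels simultaneously with probability $1-o(1)$.*

To our knowledge, Ramanujan graphs of logarithmic girth were previously known only when $d-1$ is a prime power.

**Theorem B.** *For all sufficiently large $d$, every graph of maximum degree at most $d$ has a signing with*
$$\|A_s\|\le2\sqrt d+2d^{1/6}\log^2d .$$
*More generally, this bound holds for some symmetric signing of any real symmetric matrix $(a_{uv})$ with zero diagonal, $|a_{uv}|\le1$, and $\sum_va_{uv}^2\le d$ for all $u$.*

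The leading constant 2 is optimal, as large trees show.

Unlike the towers of [KPV], ours are not strongly explicit. Also, we answer Xu's question for almost every Ramanujan graph, not for all of them. The one deep external input is [HMY, Corollary 1.3]: for fixed $d$ and large $n$, about 69% of $d$-regular graphs are Ramanujan. It is used only to obtain $G_0$.

**Ideas.** For Theorem B we tilt the uniform measure on signings by a ratio of two determinants. Determinant weights appear in [JSS, B1]. Taking a ratio makes the tilt from each new vertex at most 1 and usually close to 1, so an induction in the style of the local lemma closes.

For Theorem A we force a sparse family of even cycles to be negative and choose the other signs at random. This pushes both spectral edges inward on the scale $n^{-0.6}$, which exceeds the fluctuation scale $n^{-2/3}$. The analysis borrows local resampling and an averaged self-consistent equation from [BHY, HMY], and a covariance estimate in the spirit of [C]. Section 4 shows that the lifts keep supplying the cycles we need.

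## 2. Proof of Theorem B

Notation in this section is local to it. Divide the matrix by $\sqrt d$, so that $a_{uv}^2\le1/d$ and $\sum_va_{uv}^2\le1$. Put
$$\beta=d^{-1/6}\log d,\qquad m=1-\beta,\qquad \rho=m+m^{-1},\qquad\delta=\beta^2/100,\qquad r=\rho-\delta,$$
and put $p=\log d$ and $t=\log^3d$. Then $r<2+2\beta^2$ and $\sqrt{t/d}=\beta^3\log^{-3/2}d$.

For a vertex set $S$, let $A_S$ be the principal submatrix on $S$ with independent uniform signs. Define
$$w_S=\mathbf 1\{\|A_S\|<r\}\,\frac{\det(r^2-A_S^2)}{\det(\rho^2-A_S^2)} .$$
If $\mathbb Ew_S>0$, let $\mathbb P_S$ be the probability measure with density proportional to $w_S$. It is invariant under $s\mapsto-s$. On its support define
$$K_S=(\rho-A_S)^{-1},\qquad D_S=(r-A_S)^{-1}-K_S,\qquad \psi_{S,u}=\frac{(K_S(u,u)-m)_+}{\sqrt{(K_S^2)(u,u)}} .$$
Then $0\preceq K_S\preceq\delta^{-1}$, $D_S\succeq0$ and $0\le\psi_{S,u}\le1$. The last quantity is a real analogue of the hyperbolic weight of [FHS].

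We prove by induction on $|S|$ that $\mathbb Ew_S>0$ and that, for all $u\in S$,
$$\mathbb E_SD_S(u,u)\le\beta/10,\qquad\|\psi_{S,u}\|_{L^p(\mathbb P_S)}\le\beta^2/\log d. \tag{2.1}$$
Taking $S$ to be the whole vertex set then proves the theorem. The empty set is trivial.

Fix $u\in S$. Let $\nu$ be the product of $\mathbb P_{S-u}$ with uniform signs at $u$. Let $b$ be the column of $u$ restricted to $S-u$, let $K=K_{S-u}$, and put
$$Q=b^TKb,\qquad Q_2=b^TK^2b,\qquad X=\delta+b^TD_{S-u}b .$$
By Schur complements, $w_S=w_{S-u}T_+T_-$. Here $T_+=1-X/(\rho-Q)$ if $\rho-Q>X$ and $T_+=0$ otherwise, and $T_-$ is the same function of $-s$. Both factors lie in $[0,1]$.

On the support of $\mathbb P_S$ we have $K_S(u,u)=1/(\rho-Q)$ and $(K_S^2)(u,u)=(1+Q_2)/(\rho-Q)^2$. Hence
$$T_+D_S(u,u)=\frac X{(\rho-Q)^2}\le\frac1\delta,\qquad \psi_{S,u}=\frac{m(Q-m)_+}{\sqrt{1+Q_2}}. \tag{2.2}$$
Averaging over the signs at $u$ and using (2.1) for $S-u$ gives $\mathbb E_\nu X\le\delta+\beta/10$.

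With sums over $v\in S-u$, put
$$z=\sum a_{uv}^2K(v,v),\qquad N=\sum a_{uv}^2(K^2)(v,v),\qquad\bar\psi=\Big(\sum a_{uv}^2\psi_{S-u,v}^2\Big)^{1/2}.$$
Then $N\le z/\delta$. Cauchy–Schwarz gives $z-m\le\bar\psi\sqrt N$, and Minkowski's inequality gives $\|\bar\psi\|_{L^p(\nu)}\le\beta^2/\log d$.

The Hanson–Wright inequality [RV] states that a quadratic form in independent uniform signs, with matrix $F$, differs from $\operatorname{tr}F$ by $O(\sqrt t\|F\|_{\rm HS}+t\|F\|)$ except with probability $2e^{-t}$. For $Q$ these two norms are at most $\sqrt{N/d}$ and $1/(d\delta)$. For $Q_2$ the same bounds hold with an extra factor $1/\delta$. So, except with $\nu$-probability $4e^{-t}$,
$$|Q-z|=O\big(\sqrt{t(1+N)/d}\big),\qquad|Q_2-N|=o(\beta)(1+N). \tag{2.3}$$

By Markov's inequality, $\bar\psi\le\beta^2/\sqrt{\log d}$ except with probability $d^{-\omega(1)}$. When this and (2.3) hold, $z-m\le o(\beta)\sqrt z$. Thus $z\le m+o(\beta)$, and then $Q\le m+o(\beta)$. Therefore, with probability $1-d^{-\omega(1)}$,
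$$0<(\rho-Q)^{-1}\le1-\beta/2 .$$
On this event $1-T_+\le X$. By symmetry,
$$\mathbb E_\nu T_+T_-\ge1-2(\delta+\beta/10)-d^{-\omega(1)}\ge1-\beta/4 .$$
So $\mathbb Ew_S>0$ and $d\mathbb P_S/d\nu\le T_+T_-/(1-\beta/4)$. Now (2.2) and (2.3) give
$$\mathbb E_SD_S(u,u)\le\frac{(1-\beta/2)^2(\delta+\beta/10)+d^{-\omega(1)}}{1-\beta/4}\le\frac\beta{10},$$
$$\|\psi_{S,u}\|_{L^p(\mathbb P_S)}\le\frac{(1-\beta/2)\big(\beta^2/\log d+O(\sqrt{t/d})\big)+(4e^{-t})^{1/p}}{1-\beta/4}\le\frac{\beta^2}{\log d}.$$
This completes the induction. ∎

## 3. Ramanujan signings

From now on $d\ge3$ is fixed, $q=d-1$, $\lg=\log_q$ and $\gamma=10^{-3}$. The number $n$ of vertices is large. We write $X\lesssim Y$ if $|X|\le CY$, and $X\prec Y$ if $|X|\le(\log n)^CY$, where $C$ depends only on $d$. *Negligible* means $n^{-\omega(1)}$. For a symmetric matrix, $H>0$ means positive definite.

Let $N_j$ be the matrix counting non-backtracking walks of length $j$ between vertices. Let $B$ be the unsigned non-backtracking matrix on directed edges, and let $\Pi$ be the projection onto constants. For a Ramanujan graph, the standard block decomposition of $B$ (see [LP]) gives
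$$\|(B/q)^j-\Pi\|\lesssim(j+1)q^{-j/2}. \tag{3.1}$$
Consequently
$$\|N_j|_{\mathbf 1^\perp}\|\lesssim(j+1)q^{j/2},\qquad q^{-j}N_j(u,v)\lesssim n^{-1}+(j+1)q^{-j/2}. \tag{3.2}$$

Put
$$g=\lfloor\gamma\lg n\rfloor,\qquad\ell=2\lfloor0.45\lg n\rfloor,\qquad M=\lceil n^{0.85}/\ell\rceil .$$
A *frame* in $G$ is a family of vertex-disjoint cycles with two properties.

- It consists of all cycles of length at most $g$, called *short*, and of $M$ cycles of length $\ell$, called *long*.
- No non-backtracking walk of length between $1$ and $10g$ avoids the frame's edges and has both ends on the frame.

The sign $s(p)$ of a walk or cycle $p$ is the product of its edge signs.

**Proposition 1.** *Let $G$ be a $d$-regular Ramanujan graph on $n$ vertices with a frame, and suppose that*
$$\sum_{1\le j\le5\lg n}q^{-j}\operatorname{tr}B^j\le n^\gamma. \tag{3.3}$$
*Choose $s$ uniformly among the signings that make every frame cycle negative. Then $\|A_s\|<2\sqrt q$ except with negligible probability.*

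The proof occupies the rest of this section.

### 3.1. Setup

For a signed graph $X$ and $0\le\mu\le q^{-1/2}$, consider the normalized Ihara–Bass matrix
$$H_X=\frac{I-\mu A_{X,s}+\mu^2(\deg_X-I)}{1-\mu^2}.$$
At $\mu=q^{-1/2}$, the condition $H_G>0$ says exactly that $\lambda_{\max}(A_s)<2\sqrt q$.

Write $P_t=\begin{pmatrix}1&t\\t&1\end{pmatrix}$. Then $H_X-I$ is a sum over edges, where $e$ contributes $P_{\mu s_e}^{-1}-I$ on its endpoints. We always have $\|H_X\|\lesssim1$. If $X$ is a forest or a cycle, then $H_X>0$ and
$$H_X^{-1}(u,v)=\sum_ps(p)\mu^{|p|}, \tag{3.4}$$
where the sum is over non-backtracking walks from $u$ to $v$. If $X$ is a cycle or a single edge, then $\|H_X^{-1}\|\lesssim1$.

Let $\Gamma$ be $G$ with the edges of the short cycles deleted. It has girth greater than $g$. By (3.3), the short cycles contain at most $n^{2\gamma}$ vertices.

Write $H=H_\Gamma$, $R=H^{-1}$ and $R^e=H_{\Gamma-e}^{-1}$. Put $P(u,v)=s(p)\mu^{|p|}$ if $\Gamma$ has a path $p$ of length at most $g/2$ from $u$ to $v$, and $P(u,v)=0$ otherwise. Let $\Delta=R-P$. Set
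$$\Lambda=\log^2n,\qquad h=\lfloor g/30\rfloor,\qquad\theta=n^{-\gamma/10},\qquad\alpha=n^{-0.3}\theta^{1/2}.$$
Call $\mu$ *tame* for $s$ if $H>0$ and all entries of $\Delta$ have absolute value at most $\theta$. We will increase $\mu$ along the grid $\mu_k=kn^{-10}q^{-1/2}$, $0\le k\le n^{10}$.

We use Schur complements in the following form, where square brackets denote submatrices. For $U\subset V$ put $W=\big(I,\,-H[U,U^c]H[U^c]^{-1}\big)$. Then
$$R[U,V]=R[U]W,\qquad R=W^TR[U]W+\big(0\oplus H[U^c]^{-1}\big). \tag{3.5}$$
Suppose $H>0$, and add to $H$ a symmetric matrix $Z$ supported on $U\times U$. Then $W$ is unchanged, $R[U]^{-1}$ changes by $Z$, and $H+Z>0$ if and only if $R[U]^{-1}+Z>0$.

### 3.2. Edge identities

In this subsection $\mu$ is tame. For a directed edge $e=(a,b)$ of $\Gamma$ with reverse $\bar e$, put $t=\mu s_e$ and
$$\eta_e=\frac{\delta_b-t\delta_a}{1-\mu^2},\qquad y_e=\eta_e^T\Delta\eta_e,\qquad z_e=\eta_e^T\Delta\eta_{\bar e},\qquad\xi_e=tz_e .$$
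Set $y,z,\xi$ equal to zero on deleted edges. The averages $\bar y,\bar\xi$ and the norm $\|\cdot\|_2$ refer to the uniform probability measure on the $dn$ directed edges of $G$.

**Linear identities.** A direct computation gives
$$H\delta_b=\eta_e-\mu\sum_fs_f\eta_f,$$
where $f$ runs over the edges of $\Gamma$ leaving $b$ other than $\bar e$. By (3.4), $\Delta H\delta_b$ vanishes at $b$ and its neighbors. For edges $f,f'$ leaving $b$, put $c_{ff'}=\mu^2s_fs_{f'}\eta_f^T\Delta\eta_{f'}$. It follows that
$$y_e=\sum_{f,f'\ne\bar e}c_{ff'},\qquad\xi_e=\xi_{\bar e}=\sum_{f\ne\bar e}c_{f\bar e}.$$
Separating the terms with $f=f'$ gives, on the edges of $\Gamma$,
$$y=\mu^2By+B\xi-\xi. \tag{3.6}$$
Since $\delta_b=\eta_e+t\eta_{\bar e}$, we also have
$$\Delta(b,b)=y_e+2\xi_e+\mu^2y_{\bar e}. \tag{3.7}$$
Put $\tau=(1-q\mu^2)/(d-2)$. Averaging (3.6) and (3.7) yields
$$\bar\xi=\tau\bar y+O(n^{-0.9}),\qquad\tfrac1n\operatorname{tr}R=1+(1+\mu^2+2\tau)\bar y+O(n^{-0.9}). \tag{3.8}$$

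**Changing one edge.** Take $U=\{a,b\}$ and write $R[U]^{-1}=P_t^{-1}-\Xi$, so that $\|\Xi\|\lesssim\theta$. Flipping the sign of $e$ replaces $t$ by $-t$, and deleting $e$ replaces $t$ by $0$. Both operations preserve $\Xi$ and the positivity of $H$. The columns of $P_t^{-1}$ are $\eta_{\bar e}$ and $\eta_e$, so
$$Y_e:=\begin{pmatrix}y_{\bar e}&z_e\\z_e&y_e\end{pmatrix}=P_t^{-1}(R[U]-P_t)P_t^{-1}=\Xi+\Xi P_t\Xi+O(\|\Xi\|^3).$$
Let $\xi_e^*$ be the value of $\xi_e$ after flipping $e$. Comparing the expansions at $t$, $0$ and $-t$ gives
$$|z_e|\lesssim|R^e(a,b)|+y_e^2+y_{\bar e}^2, \tag{3.9}$$
$$\tfrac12(\xi_e+\xi_e^*)=\mu^2(y_ey_{\bar e}+z_e^2)+O(\|Y_e\|^3). \tag{3.10}$$
For any vertex $v$, (3.5) shows that $P_t^{-1}R[U,v]$ and $R^e[U,v]$ both equal $(I+O(\|\Xi\|))W\delta_v$. Since $\|W\delta_v\|\lesssim1$, we get
$$|\eta_e^TR\delta_v|\lesssim|R^e(b,v)|+\|Y_e\|. \tag{3.11}$$

### 3.3. A mean value inequality

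For a subgraph $X$, let $N_j^X$ count non-backtracking walks in $X$. Put $\mathcal G_X^{(L)}=\sum_{0\le j\le L}q^{-j}N_j^X$ and $\mathcal G_X=\mathcal G_X^{(4\lg n)}$.

**Lemma 2.** *There is an event $\Omega$, whose complement has negligible probability, on which the following holds. At every tame grid point, for $X=\Gamma$ and for each $X=\Gamma-e$,*
$$H_X^{-1}(u,v)^2\prec\mathcal G_X(u,v)+\tfrac1n\|H_X^{-1}\delta_v\|^2\qquad(u,v\in V).$$

*Proof.* Let $U$ be the ball of radius $h$ about $u$ in $X$. It induces a tree $T$. We first show that at a tame point
$$H_X^{-1}[U]=H_T^{-1}+O(\theta)\quad\text{entrywise}. \tag{3.12}$$
For $X=\Gamma$ this is tameness. For $X=\Gamma-e$ with $e=ab$, formula (3.5) expresses $R^e(x,x')$ as a Lipschitz function of the entries of $R$ on $\{x,x',a,b\}$. There are two cases.

- Suppose $e$ is within distance $g/4$ of $U$. Then $T$ and $e$ lie in a subtree of $\Gamma$ of diameter at most $g/2$. Evaluating the same function at $P$ gives the inverse for this subtree with $e$ deleted, which equals $H_T^{-1}$ on $U$.
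- Otherwise the entries of $R$ between $U$ and $\{a,b\}$ are $O(\theta)$. Deleting $e$ then changes the entries of $R[U]$ by $O(\theta^2)$.

This proves (3.12).

Now let $v\notin U$, and put $w=W\delta_v$, where $W$ is as in (3.5) for $H_X$ and $U$. The vector $w$ is supported on the sphere of radius $h$ and does not depend on the signs in $T$.

By the definition of a frame, the frame edges in $T$ form at most one path. So all but at most two of the edges of $T$ entering the sphere carry uniform signs independent of all other signs. By (3.4) and Hoeffding's inequality,
$$\Big|\sum_xH_T^{-1}(u,x)w_x\Big|\le\sqrt\Lambda\,q^{-h/2}\|w\|$$
except with negligible probability. Let $\Omega$ be the event that this inequality holds for all grid points and all $X,u,v$ for which $w$ is defined. There are polynomially many such choices, and the definition of $\Omega$ does not refer to tameness.

Work on $\Omega$ at a tame point. Since $\theta q^h=o(1)$, (3.12) gives $\|(H_X^{-1}[U])^{-1}\|\lesssim1$. Hence $\|w\|\lesssim\|H_X^{-1}[U,v]\|$. By (3.5) and (3.12), also $|H_X^{-1}(u,v)|\lesssim\sqrt\Lambda q^{-h/2}\|w\|$.

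Put $F(u)=H_X^{-1}(u,v)^2$ and $\mathcal M=q^{-h}\sum_{j\le h}N_j^X$. Using (3.12) directly when $v\in U$, we obtain for all $u$
$$F(u)\lesssim\Lambda(\mathcal MF)(u)+\mathcal G_X^{(h)}(u,v).$$

Iterate this $J=\lceil3\lg n/h\rceil=O(1)$ times. Comparing with $G$ and using (3.2), all entries of $\mathcal M^J$ are $O(1/n)$. For the other terms, use $\mathcal M\le\mathcal G_X^{(h)}$ and the entrywise bound
$$\mathcal G_X^{(L)}\mathcal G_X^{(L')}\lesssim(L+1)\mathcal G_X^{(L+L')}.$$
This bound holds because a concatenation of two non-backtracking walks is determined by its reduced walk, a position on that walk, and a cancelled segment. The segments of length $i$ have total weight $O(q^iq^{-2i})$. Since $Jh\le4\lg n$, the lemma follows. ∎

### 3.4. One average controls the resolvent

Define
$$\varepsilon=\frac{2M\ell\mu^\ell}{dn},\qquad\Phi(y)=\tau y-\mu^2y^2+\varepsilon,\qquad\sigma=\sqrt{\tau^2+4\mu^2\varepsilon},\qquad y_*=-\frac{2\varepsilon}{\tau+\sigma}.$$
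The largest value of $\varepsilon$, attained at $\mu=q^{-1/2}$, is of order $n^{-0.6}$. It remains of this order while $1-q\mu^2\le1/\ell$. Hence, for all $\mu$,
$$\Phi(y_*+x)=x(\sigma-\mu^2x),\qquad\sigma\gtrsim n^{-0.3},\qquad|y_*|\lesssim n^{-0.3},\qquad|dy_*/d\mu|\lesssim1. \tag{3.13}$$
The last bound follows by differentiating $\Phi(y_*)=0$.

Put $x_k=\bar y(\mu_k)-y_*(\mu_k)$ if $H(\mu_k)>0$, and $x_k=\infty$ otherwise. Let $D_k=\max_{i\le k}|x_i|$. Note that $x_0=0$.

**Lemma 3.** *Suppose that $s\in\Omega$ and $D_k\le3\alpha$. Then each $\mu_i$ with $i\le k$ is tame, and at these points*
$$\max_v\|R\delta_v\|^2\prec n\alpha^2,\qquad\|z\|_2+\|y-\bar y\|_2\prec\alpha, \tag{3.14}$$
$$H_X^{-1}(u,v)^2\prec\mathcal G_X(u,v)+\alpha^2\prec q^{-\operatorname{dist}_X(u,v)/2}+\alpha^2\qquad(X=\Gamma,\ \Gamma-e). \tag{3.15}$$
*If $k<n^{10}$, then also $|x_{k+1}-x_k|\le n^{-5}$.*

*Proof.* The point $\mu_0=0$ is tame. Suppose that $\mu_0,\dots,\mu_i$ are tame, where $i\le k$, and let $\mu=\mu_i$.

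*Step 1: $\operatorname{tr}R^2\lesssim n^2\alpha^2$.* If $\mu\le1/(2d)$, then $\|R\|\lesssim1$ and the claim is clear. Otherwise choose a grid point $\mu'\in[\mu-2\alpha,\mu-\alpha]$, and set
$$L(\mu)=(\mu^{-1}-\mu)H=\mu^{-1}I+\mu(\deg_\Gamma-I)-A_{\Gamma,s}.$$
Since $\deg_\Gamma-1\le\mu^{-2}$, we have $L(\mu')\succeq L(\mu)+\alpha^2I$. By (3.8), (3.13) and $D_k\le3\alpha$, the eigenvalues $\lambda$ of $L(\mu)$ therefore satisfy
$$\sum_\lambda\Big(\frac1\lambda-\frac1{\lambda+\alpha^2}\Big)\le\operatorname{tr}L(\mu)^{-1}-\operatorname{tr}L(\mu')^{-1}\lesssim n\alpha .$$
Each summand is at least $1/(2\lambda)$ if $\lambda\le\alpha^2$, and at least $\alpha^2/(2\lambda^2)$ otherwise. Thus
$$\sum_\lambda\lambda^{-2}\lesssim n^2\alpha^2+n/\alpha\lesssim n^2\alpha^2,$$
because $\alpha\ge n^{-1/3}$.

*Step 2: entries.* Sum Lemma 2 for $X=\Gamma$ over $v$. With Step 1, this gives the first bound in (3.14). By (3.5), the columns of each $R^e$ obey the same bound. Lemma 2 and (3.2) now give (3.15).

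*Step 3: mean squares.* For $e=(a,b)$ we have $N_j^{\Gamma-e}(a,b)\le B^{j+1}(e,e)$. So by (3.3) and (3.15), the average of $R^e(a,b)^2$ is $\prec\alpha^2$. Since $\bar y^2\lesssim n^{-0.6}$ and $\|y\|_\infty\lesssim\theta$, (3.9) gives
$$\|z\|_2\prec\alpha+\theta\|y-\bar y\|_2 .$$
By (3.1), $I-\mu^2B$ has a bounded inverse on $\mathbf 1^\perp$. So (3.6) gives
$$\|y-\bar y\|_2\lesssim\|z\|_2+n^{-0.45},$$
where the last term accounts for deleted edges. These two inequalities prove the second bound in (3.14).

*Step 4: tameness improves.* Let $\theta_1=n^{-\gamma/8}$. By (3.15), $H_X^{-1}(u,v)\prec\theta_1$ whenever $\operatorname{dist}_X(u,v)\ge g/2$. Then (3.9) gives $\|z\|_\infty\prec\theta_1$.

By (3.6), $|y|\le(B/q)|y|+O(\|z\|_\infty)$ on all directed edges of $G$. Iterating $\lceil3\lg n\rceil$ times and using (3.1), we get
$$\|y\|_\infty\prec\|y\|_2+\theta_1\prec\theta_1 .$$
So $\Delta(v,v)\prec\theta_1$ for all $v$, by (3.7).

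Now follow a path of length at most $g/2$ starting at $v$. For each edge $e=(a,b)$ on it,
$$\Delta(b,v)=\mu s_e\Delta(a,v)+(1-\mu^2)\eta_e^TR\delta_v .$$
The girth gives $\operatorname{dist}_{\Gamma-e}(b,v)\ge g/2$, so the last term is $\prec\theta_1$ by (3.11). Hence $\Delta(u,v)\prec\theta_1$ for pairs at distance at most $g/2$. For all other pairs $\Delta(u,v)=R(u,v)\prec\theta_1$. Thus every entry of $\Delta$ has absolute value at most $\theta/2$.

Finally, $\|R\|\le n$ by Step 1. Moving to the next grid point therefore keeps $H>0$ and changes $R$ by $O(n^{-8})$ in norm. So that point is tame, and $|x_{i+1}-x_i|\le n^{-5}$. ∎

### 3.5. The effect of a negative cycle

A *block* is either a long cycle or a single edge of $\Gamma$ lying on no long cycle. Signs in different blocks are independent. Let $\mathbb E_\beta$ denote expectation over the signs in the block $\beta$. Put
$$\phi_\beta=\sum_{e\in\beta}\tfrac12(\xi_e-\xi_e^*),$$
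where the sum is over undirected edges.

**Lemma 4.** *Suppose that $s\in\Omega$ and $D_k\le3\alpha$. Let $\beta$ be a block and let $\mu=\mu_i$ with $i\le k$.*

1. *After any change of the signs in $\beta$, we still have $H>0$ and $|\phi_\beta|\lesssim\ell$, and $x_i$ has changed by $\prec\alpha^2$.*
2. *If $\beta$ is an edge, then $\mathbb E_\beta\phi_\beta=0$. If $\beta$ is a cycle, then $\mathbb E_\beta\phi_\beta=-\ell\mu^\ell(1+O(\ell^4\theta))$.*

*Proof.* Let $U$ be the vertex set of $\beta$. Any path in $\Gamma$ of length at most $g/2$ between vertices of $U$ lies in $\beta$. So tameness and (3.4) give $R[U]=H_\beta^{-1}+O(\theta)$ entrywise. Therefore
$$R[U]^{-1}=H_\beta-\Xi,\qquad\|\Xi\|\lesssim\ell\theta,$$
where $\Xi$ does not depend on the signs in $\beta$. For every choice of these signs, $H$ is then positive definite and $\|R[U]\|\lesssim1$.

By (3.5) and (3.14), changing these signs changes $R$ by $\prec n\alpha^2$ in trace norm. We have
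$$\bar y=\frac1{dn}\sum_e\Big(\eta_e^TR\eta_e-\frac1{1-\mu^2}\Big),$$
where the sum is over the directed edges of $\Gamma$. Here $\|\sum_e\eta_e\eta_e^T\|\lesssim1$, and only $O(\ell)$ of the vectors $\eta_e$ change. This proves (1).

For a single edge, (2) holds by symmetry. For a cycle, let $\mathbb E^\circ$ be the average over all $2^\ell$ sign choices on $\beta$. Then $\mathbb E_\beta[\,\cdot\,]=\mathbb E^\circ[(1-s(\beta))\,\cdot\,]$, so
$$\mathbb E_\beta\,\tfrac12(\xi_e-\xi_e^*)=-\mathbb E^\circ[s(\beta)\xi_e].$$
Substitute the expansion $R[U]=\sum_{m\ge0}H_\beta^{-1}(\Xi H_\beta^{-1})^m$ into
$$\xi_e=\mu s_e\,\eta_e^TR\eta_{\bar e}+\frac{\mu^2}{1-\mu^2}.$$
By (3.4), the constant and the term $m=0$ add up to $s(\beta)\mu^\ell/(1-s(\beta)\mu^\ell)$. They contribute $\mu^\ell/(1-\mu^{2\ell})$ to $\mathbb E^\circ[s(\beta)\xi_e]$.

For $m\ge1$, expand the $m$th term by (3.4) as a sum over $m+1$ non-backtracking walks in $\beta$. There are at most $2\ell$ such walks of each length. A summand survives the averaging only if its walks cover all $\ell-1$ edges other than $e$. So the terms with $m\geq1$ contribute at most a constant times
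$$\mu\ell\sum_{j\ge\ell-1}\mu^j\sum_{m\ge1}\binom{j+m}m(2\ell\|\Xi\|)^m\lesssim\ell^4\theta\mu^\ell .$$
Here we used $\sum_{m\ge0}\binom{j+m}mx^m=(1-x)^{-j-1}$. Summing over $e\in\beta$ proves (2). ∎

### 3.6. The average cannot escape

Fix $k$, work at $\mu_k$, and write $\tilde\phi_\beta=\phi_\beta-\mathbb E_\beta\phi_\beta$. On $\Omega\cap\{D_k\le3\alpha\}$, equations (3.10) and (3.14) give
$$\bar\xi-\mu^2\bar y^2-\frac2{dn}\sum_\beta\phi_\beta\prec\alpha^2 .$$
Here we used $|\bar y|^3\lesssim n^{-0.9}$, and the fact that the average of $y_ey_{\bar e}$ is $\bar y^2+O(\|y-\bar y\|_2^2)$.

Combine this with (3.8), Lemma 4(2) and the bound $\theta\varepsilon\lesssim\alpha^2$. On the same event we obtain
$$\Phi(\bar y)-\frac2{dn}\sum_\beta\tilde\phi_\beta\prec\alpha^2,\qquad\frac1n\sum_\beta|\tilde\phi_\beta|\prec\alpha. \tag{3.16}$$
The second bound uses $|\xi_e-\xi_e^*|\lesssim|z_e|+\|Y_e\|^2$ and (3.14).

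Fix a sign $\pm$ and define
$$\Psi=\max\big(|x_k\mp2\alpha|,\ D_k-2\alpha\big),\qquad\chi=\mathbf 1_\Omega\,\big(e^{-\Lambda\Psi/\alpha}-e^{-\Lambda}\big)_+ .$$
If $\chi>0$, then $D_k<3\alpha$ and $\alpha<\pm x_k<3\alpha$. Since $\alpha=o(\sigma)$, (3.13) then gives
$$\pm\Phi(\bar y)\ge c\,\alpha n^{-0.3}=c\,\alpha^2\theta^{-1/2} \tag{3.17}$$
for a constant $c>0$.

For each block $\beta$, group the signings into classes that agree outside $\beta$. By Lemma 4, $\tilde\phi_\beta$ is defined and is $O(\ell)$ on every class that meets $\{\chi>0\}$. Set it equal to zero on the other classes. Then
$$\mathbb E[\chi\tilde\phi_\beta]=\mathbb E[(\chi-\mathbb E_\beta\chi)\tilde\phi_\beta].$$

The classes not contained in $\Omega$ have total probability at most $2^\ell\,\mathbb P(\Omega^c)$, which is negligible. On a class that is contained in $\Omega$ and meets $\{\chi>0\}$, Lemma 4(1) shows that $\Psi$ varies by $\prec\alpha^2$. On such a class $|\chi-\mathbb E_\beta\chi|\prec\alpha(\chi+e^{-\Lambda})$. Hence
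$$\mathbb E[\chi\tilde\phi_\beta]\prec\alpha\,\mathbb E[\chi|\tilde\phi_\beta|]+n^{-\omega(1)}.$$
Sum over $\beta$ and apply (3.16) and (3.17). This gives
$$\alpha^2\theta^{-1/2}\,\mathbb E\chi\prec\alpha^2\,\mathbb E\chi+n^{-\omega(1)}.$$
Since $\theta^{-1/2}$ is a positive power of $n$, $\mathbb E\chi$ is negligible.

Now suppose that $s\in\Omega$ and that $k$ is the first index with $|x_k|\ge2\alpha$. By Lemma 3, $D_k=|x_k|\le2\alpha+n^{-5}$. So $\chi\ge1/2$ for this $k$ and one choice of sign. A union bound over $k$ and the sign shows that, except with negligible probability, $s\in\Omega$ and $D_k<2\alpha$ for all $k$. In that case Lemma 3 applies at $\mu=q^{-1/2}$.

### 3.7. Restoring the short cycles

Take $\mu=q^{-1/2}$, and let $U$ be the vertex set of the short cycles. By the definition of a frame, distinct vertices of $U$ are at distance more than $10g$ in $\Gamma$. By (3.15), the off-diagonal entries of $R[U]$ are $\prec n^{-2.5\gamma}$. The diagonal entries are $1+O(\theta)$, and $|U|\le n^{2\gamma}$. Hence $\|R[U]-I\|=o(1)$.

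We have $H_G-H_\Gamma=\bigoplus_C(H_C-I)$, where $C$ runs over the short cycles. Moreover
$$R[U]^{-1}+\bigoplus_C(H_C-I)=\bigoplus_CH_C+o(1)>0 .$$
So $H_G>0$, whatever the signs on the short cycles are. That is, $\lambda_{\max}(A_s)<2\sqrt q$.

Because $\ell$ is even, $s$ and $-s$ have the same distribution on $\Gamma$. The same conclusion therefore holds for $-s$, and Proposition 1 is proved. ∎

## 4. Building the tower

It remains to show that the hypotheses of Proposition 1 hold at every level.

### 4.1. Good graphs

A *core* is a connected subgraph of minimum degree at least 2. Its *rank* is $|E|-|V|+1$. Let $w_r(G,m)$ be the sum of $q^{-|E(Q)|}$ over the cores $Q\subset G$ of rank $r$ with at most $m$ edges. Let $Z_j(G)$ be the number of cycles of length $j$.

There are at most $m^{3r}$ isomorphism types of such cores. Indeed, each is built from a cycle by $r-1$ times adding a walk that starts on the current graph and stops on first reaching an earlier vertex.

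Call a $d$-regular graph on $n$ vertices *sparse* if, for $m=5\lg n$,
$$\sum_{r\ge1}w_r(G,m)\le n^{\gamma/2},\qquad\sum_{r\ge2}w_r(G,m)\le n^{-0.99}.$$
Call it *good* if it is Ramanujan and sparse, and $Z_\ell\ge n^{0.89}$, where $\ell=\ell(n)$.

Put $c_0=\gamma/20$ and $T=5/c_0$. A sparse graph has the following properties.

**(S1)** *Every connected subgraph with fewer than $0.99\lg n$ edges has at most one cycle.* This is immediate from the second sparsity bound.

**(S2)** *Every core with at most $T\lg n$ edges has rank at most a constant $r_0$.* To see this, partition the vertices of a spanning tree into $O(1)$ subtrees with at most $0.3\lg n$ vertices each. By (S1), any two of these subtrees span only $O(1)$ further edges.

**(S3)** *Such a core carries $\prec1$ non-backtracking walks of length at most $T\lg n$.* A graph with at most one cycle has at most two non-backtracking walks with given ends and given length. By (S1), the same holds in $G$ for lengths at most $0.3\lg n$. Now cut a longer walk into $O(1)$ such pieces and specify their ends.

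A closed walk counted by $\operatorname{tr}B^j$ traces out a core with at most $j$ edges. So by (S3), a sparse graph satisfies (3.3). If the core is a cycle of length less than $j$, then its length is at most $j/2$. Hence also
$$\operatorname{tr}B^j-2jZ_j\prec q^jn^{-0.99}+q^{j/2}n^{\gamma}\qquad(1\le j\le5\lg n). \tag{4.1}$$

**Lemma 5.** *A good graph has a frame, and one can be found in polynomial time.*

*Proof.* Discard each $\ell$-cycle that lies in a core of rank at least 2 with at most $2\ell+10g$ edges. By sparsity and (S2), the number discarded is
$$\lesssim q^{2\ell+10g}n^{-0.99}\le n^{0.82}.$$
Take any $M$ of the remaining $\ell$-cycles, together with all short cycles.

Suppose two of these cycles meet, or there is a walk forbidden by the definition of a frame. Then the one or two cycles involved, together with the walk, form a core of rank at least 2 with at most $2\ell+10g$ edges. So these cycles are short. The core then has at most $12g$ edges, contradicting (S1).

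All connected subgraphs with $O(\log n)$ edges can be listed in polynomial time. ∎

### 4.2. The base graph

Put $\kappa=4\cdot64^{r_0}/c_0$. For $a\in\{1,2\}$ define
$$W_a(G,m)=\sum_{r\ge a}\kappa^rw_r(G,m).$$

**Lemma 6.** *With probability $1-o(1)$, a uniformly random $d$-regular graph on $n$ vertices satisfies*
$$W_a(G,T\lg n)\le n^{1-a+c_0}\quad(a=1,2),\qquad Z_j\ge\frac{q^j}{4j}\quad(0.8\lg n\le j\le4\lg n). \tag{4.2}$$

*Proof.* The configuration model is simple with probability bounded below, so we may work in that model. Let $m=T\lg n$. For a core type with $v$ vertices, $e\le m$ edges and rank $r$, the expected number of copies is at most
$$\frac{n^vd^vq^{2e-v}}{(dn-2m)^e}\le2n^{1-r}q^e .$$
So $\mathbb Ew_r\le2m^{3r}n^{1-r}$ and $\mathbb EW_a\prec n^{1-a}$. Markov's inequality gives the first claim.

Direct counting gives $\mathbb EZ_j=(1+O(j^2/n))q^j/(2j)$. It also shows that disjoint pairs of cycles contribute $(1+O(j^2/n))(\mathbb EZ_j)^2$ to $\mathbb EZ_j^2$. Two distinct intersecting cycles form a core of some rank $r\ge2$, and such a core contains at most $4^r$ pairs of cycles. Therefore $\operatorname{Var}Z_j\prec q^j+q^{2j}/n$. Chebyshev's inequality and a union bound over $j$ give the second claim. ∎

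By [HMY], the Ramanujan graphs form a proportion of all $d$-regular graphs that is bounded below. So all but an $o(1)$ fraction of them satisfy (4.2). Let $G_0$ be any such graph. It is good.

### 4.3. Proof of Theorem A

Write $n_i=2^in_0$, where $n_0=|V(G_0)|$, and $g_i=g(n_i)$. If $G_i$ is good, choose a frame by Lemma 5, sample a signing as in Proposition 1, and let $G_{i+1}$ be the corresponding 2-lift. Stop at the first graph that is not good.

We show that, for each $k\ge1$, the process stops at $G_k$ with probability $O(n_k^{-\gamma/4})$. These probabilities sum to $o(1)$, so this proves the existence and algorithmic claims. All estimates below concern graphs that the process reaches.

**Girth.** A cycle of length at most $g_i$ in $G_{i+1}$ covers a core in $G_i$, which by (S1) is a short cycle. That cycle is negative, so it is covered twice. By induction,
$$\operatorname{girth}(G_i)\ge\min(2^i,\,g_{i-1}+1)\qquad(i\ge1). \tag{4.3}$$
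This proves part 2 of the theorem. It also shows that $q^{-\operatorname{girth}(G_i)}$ is bounded by a deterministic sequence with sum $O(1)$.

**Spectrum.** By Proposition 1, $G_k$ fails to be Ramanujan only with negligible probability.

**Sparsity.** Put $m=5\lg n_k$ and write $W_a(G)=W_a(G,m)$. Let $j<k$ be the least index with $n_j\ge n_k^{c_0}$. For $j\le i<k$, property (S2) applies to the cores of $G_i$ with at most $m$ edges.

Let $Q'$ be a core of $G_{i+1}$ of rank $r'\ge a$ with at most $m$ edges. Its image $Q$ in $G_i$ is a core of some rank $r$ with $a\le r\le r_0$. We bound the expected contribution to $W_a(G_{i+1})$ of all $Q'$ above a given $Q$.

First suppose that $Q'\to Q$ is an isomorphism. Such $Q'$ exist only if every cycle of $Q$ is positive, and then there are two of them. This is impossible if $Q$ contains a frame cycle. Otherwise the signs on $Q$ are independent and uniform, so it has probability $2^{-r}$.

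Now suppose that $Q'\to Q$ is not an isomorphism. Let $D\subset Q$ be the nonempty subgraph of vertices and edges that have two preimages in $Q'$. Then
$$r'=r+|E(D)|-|V(D)|\le2r,\qquad|E(Q')|=|E(Q)|+|E(D)| .$$
If $D$ is a forest, then $r'<r$. Otherwise $|E(D)|\ge\operatorname{girth}(G_i)$. The preimage of $Q$ consists of at most $6r_0$ possibly closed paths whose interior vertices have degree 2, and $Q'$ is a union of some of them. So there are at most $64^{r_0}$ choices for $Q'$.

Combining the two cases and using the choice of $\kappa$,
$$\mathbb E[W_a(G_{i+1})\mid G_0,\dots,G_i]\le\Big(2^{1-a}+\frac{c_0}4+O\big(q^{-\operatorname{girth}(G_i)}\big)\Big)W_a(G_i).$$
By (4.3), the product of these factors over $j\le i<k$ is $\lesssim(n_k/n_j)^{1-a}n_k^{c_0}$.

If $j=0$, then $W_a(G_j)\le n_0^{1-a+c_0}$ by (4.2). If $j>0$, then $n_j\le2n_k^{c_0}$ and $W_a(G_j)\prec n_j$. The latter holds because there are $\prec1$ core types by (S2), and a type with $e$ edges has $O(n_jq^e)$ copies. In both cases
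$$\mathbb E\big[W_a(G_k)\,\mathbf 1\{G_k\text{ is reached}\}\big]\prec n_k^{1-a+3c_0}.$$
By Markov's inequality, $G_k$ fails to be sparse with probability $O(n_k^{-\gamma/4})$.

**Supply of cycles.** Put $\ell=\ell(n_k)$, and now let $j<k$ be the least index with $\ell\le4\lg n_j$. We claim that
$$Z_\ell(G_j)\ge q^\ell/(4\ell)\ge2n_k^{0.89}.$$
If $j=0$, this is (4.2). If $j>0$, then $\ell\ge3\lg n_j$, so (3.1) gives $\operatorname{tr}B^\ell=(1+o(1))q^\ell$ in $G_j$. The claim then follows from (4.1).

Let $j\le i<k$ and write $Z=Z_\ell(G_i)$. Each positive cycle has two lifts, so
$$Z_\ell(G_{i+1})\ge Z+\sum_Cs(C),$$
where $C$ runs over the $\ell$-cycles of $G_i$. Frame cycles contribute at least $-n_k^{0.85}$ to this sum.

For non-frame cycles $C,C'$, we have $\mathbb E\,s(C)s(C')=0$ unless $C\triangle C'$ is a union of frame cycles. Each frame cycle in such a union must meet $C$, since otherwise it would equal $C'$. The cycle $C$ meets only $O(1)$ frame cycles, because these are more than $10g_i$ apart and $\ell\le4\lg n_i$. So each $C$ has $O(1)$ such partners $C'$, and the sum over non-frame cycles has second moment $O(Z)$.

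By Chebyshev's inequality, that sum is at least $-Z^{3/4}$ except with probability $O(Z^{-1/2})$. So as long as $Z\ge n_k^{0.89}$,
$$Z_\ell(G_{i+1})\ge(1-2n_k^{-0.04})\,Z$$
except with probability $O(n_k^{-0.4})$. There are at most $\log_2n_k$ steps. Hence $Z_\ell(G_k)\ge n_k^{0.89}$ except with probability $O(n_k^{-0.3})$.

Thus the process stops at $G_k$ with probability $O(n_k^{-\gamma/4})$, and Theorem A follows. ∎
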